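\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\sn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ree}{Re}

\begin{document}
\title{Central limit theorems for unipotent flows on compact homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a unipotent flow can satisfy the central limit theorem. For a root unipotent flow on any compact quotient of $SL(n,\R)$, $n\geq3$, the ergodic integrals of every smooth function of zero mean, divided by $\sqrt{T\log T}$, converge to a Gaussian law. For an infinite family of classical lattices the limit is nondegenerate for generic functions. We also construct uniquely ergodic unipotent flows with the same property. Both results pass to smooth time-changes.

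The proof splits the ergodic integral into $\log T$ pieces of equal variance, which have lacunary spectrum for a second, commuting, unipotent flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
Let $\Gamma$ be a cocompact lattice in a connected semisimple Lie group $G$, and let $\mu$ be the Haar probability measure on $X=G/\Gamma$. A nilpotent element $U\in\mathfrak g$ generates a unipotent flow $u^t=\exp(tU)$. Such a flow has zero entropy but typically mixes at a polynomial rate. One may therefore ask whether the ergodic integrals
\[S_Tf(x)=\int_0^Tf(u^tx)\,dt\]
fluctuate like sums of independent random variables. Let $C_0^\infty(X)$ be the space of real smooth functions of zero mean. Following \cite{DDKN}, a flow \emph{satisfies the central limit theorem} if there is a normalization $a_T$ such that $S_Tf/a_T$ converges in law to a Gaussian $\mathcal N(0,\sigma(f)^2)$ for every $f\in C_0^\infty(X)$, with $\sigma\not\equiv0$.

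The results so far have been negative. For horocycle flows, Flaminio and Forni \cite{FF} showed that the limit laws of a generic $f$ have compact support. These laws were described in \cite{BF,Rav}. Tang \cite{Tang} obtained compactly supported limit laws on quotients of $SO(n,1)$ with a small enough Laplace eigenvalue, in the course of constructing nontrivial time-changes. Gaussian laws do occur for horocycle windings \cite{DS}, with normalization $\sqrt{\log T}$, but these observables are exceptional.

Smooth systems of zero entropy that satisfy the central limit theorem were constructed in \cite{DDKN,DFK}, as skew products with exponentially mixing fibers. See also the recent preprint \cite{GB} on real-analytic systems of zero topological entropy. To our knowledge, no unipotent flow was known to satisfy the central limit theorem. We prove that some of the most classical ones do.

For a real step function $w$ with compact support, put
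\[S^w_Tf=\int_\R w(t/T)\,f\circ u^t\,dt.\]

\begin{defn}
A real function $f\in L^2(X)$ of zero mean is \emph{Brownian} if there is $\sigma(f)\geq0$ such that, for every $w$,
\[\frac{S_T^wf}{\sqrt{T\log T}}\longrightarrow\mathcal N\big(0,\sigma(f)^2\|w\|_2^2\big)\qquad(T\to\infty)\]
in law and with convergence of second moments.
\end{defn}

In particular, the finite-dimensional distributions of $t\mapsto S_{tT}f/\sqrt{T\log T}$ then converge to those of $\sigma(f)$ times a standard Brownian motion.

Let $F\neq\mathbf Q$ be a totally real number field, and let $E=F(\sqrt\delta)$, where $\delta\in F$ is positive at exactly one real place. An example is $E=\mathbf Q(2^{1/4})$. With the bar denoting the automorphism of $E/F$, the group
\[\Gamma_E=\{\gamma\in SL(n,\mathcal O_E):\bar\gamma^{\top}\gamma=I\}\]
is, through a real embedding of $E$, a cocompact lattice in $SL(n,\R)$ \cite{Mor}.

\begin{thm}\label{A}
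Let $n\geq3$, let $\Gamma$ be any cocompact lattice in $G=SL(n,\R)$, and let $U=E_{12}$ be the elementary matrix.
\begin{enumerate}
\item Every $f\in C_0^\infty(X)$ is Brownian, and $\sigma$ is given by \eqref{sigma}.
\item We have $\sigma\not\equiv0$ if and only if $L^2(X)$ contains one of the degenerate principal series $\pi_{s,\pm}$ of Section \ref{dual}.
\item Each $\Gamma_E$ has a subgroup $\Gamma$ of finite index for which $\sigma\not\equiv0$.
\end{enumerate}
\end{thm}

Since $\sigma$ is a continuous seminorm, it is then positive outside a proper closed subspace. The same behavior is possible when all orbits equidistribute uniformly.

\begin{thm}\label{B}
For every sufficiently large $d$ there is a cocompact lattice in $G=PSL(2,\R)^d$ for which the diagonal unipotent flow is uniquely ergodic and every $f\in C_0^\infty(X)$ is Brownian. Here $\sigma(f)=\sqrt2\,|\cD(f)|$ for a nonzero distribution $\cD$.
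\end{thm}

In \cite{Tang} the correlations decay more slowly than $1/|t|$, and one scale dominates the ergodic integral. In our theorems they decay exactly like $1/|t|$, and $\log T$ scales contribute equally. This is essential, because faster decay does not give a central limit theorem.

\begin{thm}\label{C}
In the setting of Theorem \ref{A}, suppose that $\sigma\not\equiv0$. Then there is $f\in C_0^\infty(X)$ whose correlations decay faster than any power, such that every limit law of $S_Tf/\sqrt T$ has positive variance and compact support.
\end{thm}

Let $\tau>0$ be smooth with $\mu(\tau)=1$. The \emph{time-change} $\phi^\tau_t$ is the flow of $U/\tau$. It preserves $\tau\mu$.

\begin{cor}\label{D}
Let $u^t$ be a flow as in Theorem \ref{A} with $\sigma\not\equiv0$, or as in Theorem \ref{B}.
\begin{enumerate}
\item The map $u^1$ satisfies the central limit theorem, with normalization $\sqrt{N\log N}$.
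\item Every smooth time-change $\phi^\tau_t$ satisfies the central limit theorem, with normalization $\sqrt{T\log T}$ and variance $\sigma(f\tau)^2$.
\item If $\sigma(\tau-1)>0$, then $\phi_t^\tau$ is not measurably conjugate to $u^t$.
\end{enumerate}
\end{cor}

\begin{rem}
We do not prove tightness in $C[0,1]$. We do not decide whether $\sigma\equiv0$ for lattices outside the family above. We also do not treat quotients of $SO(n,1)$ at the endpoint of Tang's range of eigenvalues.
\end{rem}

\subsection{Structure of the paper}
Section \ref{prelim} fixes notation and deduces Corollary \ref{D}. Section \ref{crit} proves a Gaussian criterion for sums with lacunary spectrum. Section \ref{sln} proves Theorems \ref{A} and \ref{C}, and Section \ref{prod} proves Theorem \ref{B}.

Several ideas come from earlier work. The criterion is in the spirit of Salem--Zygmund \cite{SZ} and is proved by Lindeberg's telescoping. The same borderline is known for functionals of Gaussian processes \cite{BM}. Cutting a hyperbolic region into diagonal translates of one box is the starting point of the Diophantine limit theorems in \cite{DFV,BG}. Lemma \ref{uniform} follows Howe's method \cite{HT}. The theta construction in Section \ref{theta} goes back to Kazhdan \cite{Kaz}, and its outcome is known to experts (see the discussion in \cite{TW}). Lemma \ref{four} uses the shearing idea of Marcus \cite{Mar}.

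\section{Preliminaries}\label{prelim}
\subsection{Definitions}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(X)$, and $\pi(g)f=f\circ g^{-1}$. The notation $A\ll B$ means $|A|\leq CB$. The space $L^2(X)$ is a sum of irreducible subspaces with finite multiplicities. This sum is also orthogonal for the Sobolev norms $\|\cdot\|_{W^N}$ defined by $-\sum X_i^2$, where $(X_i)$ is a basis of $\mathfrak g$. Smooth vectors are smooth functions. We fix $N$ large.

There is $\eta\in(0,1)$ such that, for $f,f'$ of zero mean,
\begin{equation}\label{mix}
\langle f\circ u^t,f'\rangle\ll(1+|t|)^{-\eta}\|f\|_{W^N}\|f'\|_{W^N}.
\end{equation}
This holds for every unipotent flow on a compact quotient of $SL(n,\R)$ or $PSL(2,\R)$ \cite{KM}. It follows for products of horocycle flows by expanding in product functions, as in Section \ref{reduce}.

For a one-parameter subgroup $z^r$, the \emph{$z$-spectrum} of $f$ is the support of the measure whose Fourier transform is $\langle f\circ z^r,f\rangle$. Put
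\[c_f(t)=\langle f\circ u^t,f\rangle,\qquad \sn f_w=\limsup_{T\to\infty}\frac{\|S_T^wf\|}{\sqrt{T\log T}}.\]
We have
\begin{equation}\label{var}
\|S_T^wf\|^2=T\int c_f(t)\,\tilde w(t/T)\,dt,\qquad \tilde w(t)=\int w(r+t)w(r)\,dr.
\end{equation}
The function $\tilde w$ is Lipschitz with compact support, and $\tilde w(0)=\|w\|_2^2$. Hence $\sn f_w=0$ if $c_f$ is integrable. In general, for $T\geq2$,
\begin{equation}\label{var2}
\|S_T^wf\|^2\ll_w T\log T\cdot\sup_t(1+|t|)|c_f(t)|.
\end{equation}

\begin{lem}\label{closed}
If each $f_k$ is Brownian and $\sn{f-f_k}_w\to0$ for every $w$, then $f$ is Brownian and $\sigma(f)=\lim\sigma(f_k)$.
\end{lem}
\begin{proof}
Taking $w=1_{[0,1]}$ shows that $\sigma(f_k)$ is a Cauchy sequence. The norm and the characteristic function of a random variable are Lipschitz functions of it in $L^2$.
\end{proof}

\subsection{Time-changes}
\begin{proof}[Proof of Corollary \ref{D}, assuming Theorems \ref{A} and \ref{B}]
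(1) We have $f-S_1f=Ug$ with $g=-\int_0^1(1-t)f\circ u^t\,dt$. It suffices to show that $c_{Ug}$ is summable over the integers. Choose $a^r=\exp(rA)$ with $a^ru^ta^{-r}=u^{te^r}$, and let $g'=Ug$. Differentiating $\langle g\circ u^{te^r},g'\rangle=\langle g\circ a^r\circ u^t,g'\circ a^r\rangle$ at $r=0$ gives
\[t\,c_{Ug}(t)=\langle (Ag)\circ u^t,g'\rangle+\langle g\circ u^t,Ag'\rangle.\]
So $c_{Ug}(t)\ll|t|^{-1-\eta}$ by \eqref{mix}.

(2) Let $g=f\tau$ have zero mean. Then $\int_0^Tf\circ\phi_t^\tau\,dt=S_{T'}g$, where $T'=T'(x)$ solves $S_{T'}\tau=T$. Since $|T'-T|\ll|S_T(\tau-1)|$, the ratio $(T'-T)/\sqrt{T\log T}$ is tight. By Birkhoff's theorem, $L^{-1}\sup_{|t|\leq L}|S_tg|\to0$ in measure. Applying this at $u^Tx$ gives $S_{T'}g-S_Tg=o(\sqrt{T\log T})$ in measure.

Finally, $E_T=\exp(i\theta S_Tg/\sqrt{T\log T})$ satisfies $\|E_T\circ u^t-E_T\|_\infty\to0$ for each $t$. The mean ergodic theorem, applied to $\tau$, gives $\mu(\tau E_T)-\mu(E_T)\to0$. So the limit laws under $\mu$ and $\tau\mu$ agree.

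(3) Lindenstrauss and Wei \cite[Theorem 1.1]{LW} proved that every even Kakutani equivalence of an ergodic unipotent flow with itself is cohomologous to an isomorphism, unless $U$ lies in an ideal isomorphic to $\mathfrak{sl}_2(\R)$. A conjugacy would be such an equivalence, with cocycle $S_t\tau$. Then $S_T(\tau-1)=b\circ u^T-b$ for a measurable function $b$. This family is tight, contradicting $\sigma(\tau-1)>0$.
\end{proof}

\section{Sums with lacunary spectrum}\label{crit}
\begin{prop}[Gaussian criterion]\label{gauss}
Let $z^r$ be a one-parameter subgroup of $G$. For large $T$, let $Y_j=Y_{j,T}$, $0\leq j<J$, be real functions in $L^2(X)$, where $J=J(T)\to\infty$. Put $Y_j=0$ for $j\geq J$. Assume:
\begin{enumerate}
\item[(a)] for some fixed $K$, the $z$-spectrum of $Y_j$ lies in $\{e^{-j-K}\leq|\zeta|\leq e^{-j+K}\}$;
\item[(b)] the family $\{Y_{j,T}^2\}$ is uniformly integrable;
\item[(c)] for each $k\geq0$, the functions $Q_j=Y_jY_{j+k}-\mu(Y_jY_{j+k})$ satisfy
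\[\lim_{R\to\infty}\limsup_{T\to\infty}\max_j\Big\|\frac1R\int_0^RQ_j\circ z^{re^j}dr\Big\|_{L^1}=0;\]
\item[(d)] $J^{-1}\|\sum_jY_j\|^2\to v$.
\end{enumerate}
Then $J^{-1/2}\sum_jY_j\to\mathcal N(0,v)$ in law.
\end{prop}

\begin{proof}
Fix $\theta\in\R$ and an integer $b>2K$. Below, $o(\cdot)$ refers to $T\to\infty$ and is uniform in $j$. The constants in $\ll$ and $O(\cdot)$ do not depend on $b$. Put
\[W_j=J^{-1/2}\sum_{l\geq j}Y_l,\qquad E_j=e^{i\theta W_j},\qquad\varphi_j=\mu(E_j).\]
Let $Z$ be the generator of $z^r$. By (a) and (b), $\|ZW_j\|\ll e^{-j}J^{-1/2}$. Hence
\begin{equation}\label{slow}
\|E_j\circ z^r-E_j\|\ll|r|e^{-j}J^{-1/2}.
\end{equation}

Let $B_j=Y_{j+1}+\dots+Y_{j+b}$ and $V_j=Y_j^2+2Y_jB_j$. We expand $E_j=E_{j+1}e^{i\theta Y_j/\sqrt J}$ to second order. In the linear term we substitute
\[E_{j+1}=E_{j+b+1}+E_{j+1}\big(1-e^{-i\theta B_j/\sqrt J}\big)\]
and expand to first order. The two remainders are bounded by constant multiples of
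\[J^{-1}\mu\big(Y_j^2\min(1,|Y_j|/\sqrt J)\big),\qquad J^{-1}\mu\big(|Y_jB_j|\min(1,|B_j|/\sqrt J)\big).\]
Both are $o(1/J)$ by (b). Therefore
\begin{equation}\label{step}
\varphi_j-\varphi_{j+1}=\frac{i\theta}{\sqrt J}\,\mu(Y_jE_{j+b+1})-\frac{\theta^2}{2J}\,\mu(V_jE_{j+1})+o(1/J).
\end{equation}

By (a), $Y_j=Z\tilde Y_j$ with $\|\tilde Y_j\|\ll e^j$. Move the difference quotient defining $Z$ onto $E_{j+b+1}$ and use \eqref{slow}. This gives $\mu(Y_jE_{j+b+1})\ll e^{-b}J^{-1/2}$.

Next let $v_j=\mu(V_j)$ and $Q=V_j-v_j$. These functions $Q$ are uniformly integrable. For fixed $R$, the invariance of $\mu$ and \eqref{slow} give
\[\mu(QE_{j+1})=\mu\Big(E_{j+1}\cdot\frac1R\int_0^RQ\circ z^{re^j}dr\Big)+o(1).\]
By (c), we conclude that $\mu(QE_{j+1})=o(1)$. So \eqref{step} becomes
\[\varphi_j=\Big(1-\frac{\theta^2v_j}{2J}\Big)\varphi_{j+1}+O(e^{-b}/J)+o(1/J).\]
By (a), $Y_j\perp Y_l$ when $|j-l|>2K$. Thus the $v_j$ are bounded and independent of $b$, and $\sum v_j=\|\sum Y_j\|^2$. Iterating from $\varphi_J=1$ and using (d), we get $\varphi_0=e^{-\theta^2v/2}+O(e^{-b})+o(1)$. Now let $b\to\infty$.
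\end{proof}

\section{Root flows on quotients of $SL(n,\R)$}\label{sln}
In this section $G=SL(n,\R)$ with $n\geq3$, and $u^t=I+tE_{12}$.

\subsection{A uniform estimate}
The usual bound for correlations in a group with property (T) has an extra logarithm. We need to remove it.

\begin{lem}\label{uniform}
For smooth $f$ of zero mean, $c_f(t)\ll(1+|t|)^{-1}\|f\|_{W^N}^2$.
\end{lem}
\begin{proof}
The subgroup $H=SL(2,\R)$ in the upper left corner normalizes $\{I+y_1E_{13}+y_2E_{23}\}\cong\R^2$. Let $P$ be the projection-valued measure of this $\R^2$. Then $\pi(h)P(B)=P(h^{-\top}B)\pi(h)$ for $h\in H$. Let $\Theta$ generate $SO(2)\subset H$. For $k\in\mathbf Z$, put
\[A_k=\{\xi\in\R^2:2^k\leq|\xi|<2^{k+1}\},\qquad b_k=\|P(A_k)f\|+\|P(A_k)\Theta f\|.\]

For $k\geq0$, differentiating along $E_{13}$ and $E_{23}$ gives $b_k\ll2^{-k}\|f\|_{W^N}$. For $0<\epsilon\leq1$, the norm $\|P(\{|\xi|\leq\epsilon\})f\|$ is bounded by a constant times the norm of the average of $f$ along $E_{13}$ over time $1/\epsilon$. By \eqref{mix} for $E_{13}$, this is $\ll\epsilon^{\eta/2}\|f\|_{W^N}$. The same holds for $\Theta f$. So $P(\{0\})f=0$ and, after enlarging $N$, $\sum_kb_k\ll\|f\|_{W^N}$.

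Let $B$ be the part of $A_k$ in a double sector of angle $\vartheta$, and let $k_\alpha\in SO(2)$ be the rotation by $\alpha$. Apply the Sobolev inequality on the circle to $\alpha\mapsto P(B)\pi(k_\alpha)f$, and then Fubini's theorem:
\begin{equation}\label{sector}
\|P(B)f\|^2\ll\int_0^{2\pi}\big(\|P(k_\alpha^{-1}B)f\|^2+\|P(k_\alpha^{-1}B)\Theta f\|^2\big)d\alpha\ll\vartheta\, b_k^2.
\end{equation}

Let $|t|\geq1$ and $M=(u^{-t})^{-\top}\in H$. Then
\[|c_f(t)|\leq\sum_{k,l}\|P(A_k\cap M^{-1}A_l)f\|\,\|P(A_l\cap MA_k)f\|.\]
Both $M$ and $M^{-1}$ expand some direction by a factor comparable to $|t|$. So the two sets lie in double sectors of angles $\ll2^{l-k}/|t|$ and $\ll2^{k-l}/|t|$. By \eqref{sector}, each term is $\ll b_kb_l/|t|$.
\end{proof}

\subsection{Unitary representations of $SL(n,\R)$}\label{dual}
For $s\in\R$, the \emph{degenerate principal series} $\pi_{s,\pm}$ acts by $\varphi\mapsto\varphi\circ g^{-1}$ on the even ($+$) or odd ($-$) functions on $\R^n\setminus\{0\}$ that are positively homogeneous of degree $-n/2+is$. Its norm is
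\[\|\varphi\|^2=\int_{\R^{n-1}}|\varphi(y,1)|^2dy.\]
The smooth vectors are the smooth such functions. The representation is irreducible, since $SL(n-1,\R)\ltimes\R^{n-1}$ already acts irreducibly on $L^2(\R^{n-1})$.

We use Vogan's classification \cite{Vog}; see also \cite{Tad}. Every irreducible unitary representation of $GL(n,\R)$ is unitarily induced from a product of blocks, whose order is immaterial. The blocks are of three kinds:
\begin{enumerate}
\item[(i)] a unitary character of $GL(m,\R)$, with real exponents $\frac{m-1}2,\frac{m-3}2,\dots,\frac{1-m}2$;
\item[(ii)] a Speh representation of $GL(2m,\R)$, with the same exponents taken twice;
\item[(iii)] a complementary series made of two copies of a block (i) or (ii), twisted by $|\det|^{\pm\alpha}$ with $0<\alpha<\frac12$.
\end{enumerate}

\begin{lem}\label{generic}
Let $\cH\subset L^2(X)$ be irreducible, nontrivial, and not isomorphic to any $\pi_{s,\pm}$. Then $\sn f_w=0$ for every smooth $f\in\cH$.
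\end{lem}
\begin{proof}
The representation $\cH$ is a summand of the restriction of an irreducible unitary representation of $GL(n,\R)$. Let $\nu_1\geq\dots\geq\nu_n=-\nu_1$ be the real exponents of the latter. It is a subquotient of the representation induced from a tempered one twisted by $\nu$. By \cite[Propositions 7.14 and 7.15]{Kna}, its $SO(n)$-finite matrix coefficients at $\diag(\lambda,1,\dots,1,\lambda^{-1})$, $\lambda\geq1$, are $\ll_\epsilon\lambda^{2\nu_1-(n-1)+\epsilon}$. The Cartan projection of $u^t$ has this form with $\lambda\asymp1+|t|$.

By hypothesis there is no block (i) with $m\geq n-1$. So a block (i) has top exponent at most $(n-3)/2$. A block (ii) or (iii) has top exponent less than $m/2$, where $m\leq\lfloor n/2\rfloor\leq n-2$. Hence $2\nu_1<n-2$, and $c_f$ is integrable for $SO(n)$-finite $f$. These vectors are dense for the $W^N$-norm, so Lemma \ref{uniform} and \eqref{var2} finish the proof.
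\end{proof}

\subsection{Ergodic integrals in the degenerate series}
Let $\varphi$ be a smooth vector of $\pi_{s,\pm}$, and let $z^r=I+rE_{1n}$. Define the \emph{symbol} of $\varphi$ and the vector $\cD\varphi$ by
\[\Phi(\zeta,y)=\frac1{\sqrt{2\pi}}\int_\R\varphi(x,y,\,\cdot\,,1)e^{-i\zeta x}dx,\qquad\cD\varphi=\sqrt{2\pi}\,\Phi(0,0).\]
Both take values in $L^2(\R^{n-3})$, which is $\mathbf C$ if $n=3$. Passing to symbols extends to a unitary map. Under it, $\pi(u^{-t})$ is multiplication by $e^{it\zeta y}$, and $\pi(z^{-r})$ is multiplication by $e^{ir\zeta}$. For $p,q>0$, the element $a(p,q)=(pq)^{-1/n}\diag(p,q,1,\dots,1)$ acts by
\begin{equation}\label{scale}
\Phi(\zeta,y)\longmapsto(pq)^{is/n}(p/q)^{1/2}\,\Phi(p\zeta,y/q).
\end{equation}

By homogeneity, $\varphi(x,y,\cdot,1)$ has norm $\ll(1+|x|+|y|)^{-3/2}$ in $L^2(\R^{n-3})$. Its derivatives in $x$ and $y$ have norm $\ll(1+|x|+|y|)^{-5/2}$. It follows that
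\begin{equation}\label{symb}
\|\Phi(\zeta,y)\|\ll\min\big(|\zeta|^{-1},(1+|y|)^{-1/2}\big),\qquad\|\Phi(\zeta,y)-\Phi(0,0)\|\ll|\zeta|^{1/2}+|y|.
\end{equation}
Put $\hat w(v)=\int w(t)e^{itv}dt$ and $J=\lfloor\log T\rfloor$. Let $\Psi$ be the vector with symbol $\Phi(0,0)\,\hat w(\zeta y)\,1_{\{e^{-1}<|\zeta|\leq1\}}$. Plancherel's formula in $y$ gives $\|\Psi\|^2=2\|w\|_2^2\|\cD\varphi\|^2$.

\begin{lem}[Renormalization]\label{renorm}
Let $a_j=a(e^j,e^j/T)$. There are constants $\omega_j$ of modulus one such that
\[\Big\|S_T^w\varphi-\sqrt T\sum_{0\leq j<J}\omega_j\pi(a_j)\Psi\Big\|\ll_{\varphi,w}\sqrt T.\]
The $z$-spectrum of $\pi(a_j)\Psi$ lies in $\{e^{-j-1}\leq|\zeta|\leq e^{-j}\}$, and these vectors are pairwise orthogonal.
\end{lem}
\begin{proof}
The symbol of $S_T^w\varphi$ is $\Phi(\zeta,y)\,T\hat w(T\zeta y)$. By \eqref{scale}, for a suitable $\omega_j$ the symbol of $\sqrt T\omega_j\pi(a_j)\Psi$ is
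\[\Phi(0,0)\,T\hat w(T\zeta y)\,1_{\{e^{-j-1}<|\zeta|\leq e^{-j}\}}.\]
This gives the last assertion. The square of the error is bounded by a constant times
\[\iint\big\|\Phi(\zeta,y)-\Phi(0,0)1_{\{e^{-J}<|\zeta|\leq1\}}\big\|^2\,k\,d\zeta\,dy,\qquad k=\frac{T^2}{(1+T|\zeta y|)^2}.\]
Note that $\int k\,dy=2T/|\zeta|$ and $\int k\,d\zeta=2T/|y|$. By \eqref{symb}, each of the following regions contributes $O(T)$.
\begin{itemize}
\item On $|\zeta|>1$ the integrand is $\ll k\zeta^{-2}$. Integrate in $y$ first.
\item On $|\zeta|\leq e^{-J}$, $|y|\leq1$, use $k\leq T^2$.
\item On $|\zeta|\leq e^{-J}$, $|y|>1$, the integrand is $\ll k/|y|$. Integrate in $\zeta$ first.
\item On $e^{-J}<|\zeta|\leq1$, $|y|\leq1$, the integrand is $\ll k|\zeta|+k|y|$. Integrate the first term in $y$ first and the second in $\zeta$ first.
\item On $e^{-J}<|\zeta|\leq1$, $|y|>1$, the integrand is $\ll(\zeta y)^{-2}$.\qedhere
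\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(1) and (2)]
Write $f=\sum f_i$ according to a decomposition of $L^2(X)$ into irreducible subspaces $\cH_i$. Let $\mathcal I$ be the set of $i$ for which $\cH_i$ is a degenerate principal series. We show that $f$ is Brownian with
\begin{equation}\label{sigma}
\sigma(f)^2=2\sum_{i\in\mathcal I}\|\cD f_i\|^2.
\end{equation}
Complex conjugation permutes the isotypic components. So $f$ is a $W^N$-limit of real finite partial sums. By Lemmas \ref{uniform} and \ref{closed} and \eqref{var2}, we may assume that the sum is finite.

The functions $S_T^wf_i$ are orthogonal. Lemmas \ref{generic} and \ref{renorm} therefore give $\|S_T^wf\|^2/(T\log T)\to\sigma(f)^2\|w\|_2^2$, with $\sigma(f)$ as in \eqref{sigma}. Since $S_T^wf$ is real, they also give, in $L^2$,
\[S_T^wf=\sqrt T\sum_{0\leq j<J}Y_j+o(\sqrt{T\log T}),\qquad Y_j=\Ree\sum_{i\in\mathcal I}\omega_{i,j}\,\Psi_i\circ a_j^{-1}.\]
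Conditions (a) and (d) of Proposition \ref{gauss} follow.

For fixed $k$ we have $a_{j+k}=a_j\,a(e^k,e^k)$. Hence $Y_j\circ a_j$ and $Y_{j+k}\circ a_j$ stay in a bounded subset of a finite-dimensional subspace of $L^2(X)$ that does not depend on $j$ or $T$. This gives (b). It also shows that the functions $Q_j\circ a_j$ stay in a compact subset of $L^1(X)$. Since $a_jz^ra_j^{-1}=z^{re^j}$,
\[Q_j\circ z^{re^j}\circ a_j=(Q_j\circ a_j)\circ z^r.\]
The flow $z^r$ is ergodic, and convergence in the $L^1$ ergodic theorem is uniform on compact sets. This gives (c), so $f$ is Brownian.

If $\mathcal I$ is empty, then $\sigma\equiv0$. Otherwise choose $i\in\mathcal I$ and a smooth $\varphi\in\cH_i$ with $\cD\varphi\neq0$. Then $\sn\varphi_w>0$ for $w\neq0$, so $\sigma$ is positive on the real or the imaginary part of $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
In a degenerate component of $L^2(X)$, take the function $\varphi$ with symbol $\alpha(\zeta)\beta(y)\gamma$. Here $0\neq\alpha\in C_c^\infty(1,2)$, the function $\beta\in C_c^\infty(\R)$ equals $1$ near $0$, and $\gamma\in C_c^\infty(\R^{n-3})$ has norm one. This vector is a Schwartz function in the chart $x_n=1$, so it is smooth. We have
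\[c_\varphi(t)=\iint|\alpha(\zeta)|^2|\beta(y)|^2e^{it\zeta y}\,d\zeta\,dy.\]
This is a Schwartz function with integral $2\pi\int|\alpha|^2d\zeta/\zeta>0$. Let $f=\Ree\varphi$. The $z$-spectra of $\varphi$ and $\bar\varphi$ are disjoint, so $c_f=\frac12\Ree c_\varphi$. By \eqref{var}, $\|S_Tf\|^2/T$ has a positive limit.

It remains to show that $\|S_T\varphi\|_\infty\ll\sqrt T$. Let $\psi$ be the smooth vector with symbol $\alpha(\zeta)(\beta(y)-\beta(2y))\gamma/(i\zeta y)$. Let $\varphi_\lambda$ and $\psi_\lambda$ be obtained by replacing $y$ with $\lambda y$ in the symbols. By \eqref{scale} they are, up to a phase, $\lambda^{-1/2}$ times translates of $\varphi$ and $\psi$. So their sup norms are $\ll\lambda^{-1/2}$. Moreover $\varphi_\lambda-\varphi_{2\lambda}=\lambda U\psi_\lambda$. Taking $2^M\asymp T$, we get
\[\|S_T\varphi\|_\infty\leq\sum_{0\leq m<M}2^{m+1}\|\psi_{2^m}\|_\infty+T\|\varphi_{2^M}\|_\infty\ll\sqrt T.\qedhere\]
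\end{proof}

\subsection{Occurrence of the degenerate series}\label{theta}
We use the transformation law of the theta series in the following form \cite{LV}. Let $\Lambda$ be the lattice spanned by a symplectic basis of a real symplectic space. Then there is a nonzero tempered distribution $\Theta$ that is an eigenvector, with eigenvalues of modulus one, for the Heisenberg operators of $\Lambda$ and for the Weil operators of a finite-index subgroup of $Sp(\Lambda)$. It is the Dirac comb in the Schr\"odinger model attached to the basis.

\begin{proof}[Proof of Theorem \ref{A}(3)]
Give $E^n$ the symplectic form $\operatorname{Tr}_{E/\mathbf Q}(\sqrt\delta\,\bar v^\top v')$. Let $\Lambda$ be spanned by a symplectic $\mathbf Q$-basis. We have
\[E^n\otimes\R=(\R^n\oplus\R^n)\oplus\mathbf C^{m},\qquad m=n([F:\mathbf Q]-1).\]
An element $\gamma\in\Gamma_E$ acts by $(\gamma,\gamma^{-\top})$ on the first summand and unitarily on the second. By Dirichlet's theorem there is a unit $\epsilon\in\mathcal O_E$ with $\epsilon\bar\epsilon=1$ and $\epsilon>1$ in our real embedding. The scalar $\epsilon$ acts in the same way.

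Realize the Weil representation on $L^2(\R^n)\otimes L^2(\R^m)$. We normalize the phases so that $g\in GL^+(n,\R)$ acts on the first factor by $\varphi\mapsto(\det g)^{-1/2}\varphi\circ g^{-1}$, and so that the unitary groups at the complex places fix a Gaussian $\varphi_0$ in the second factor. This is a true representation of these groups.

The lattice $\Lambda$ is commensurable with $\mathcal O_E^n$. So $\Theta$ transforms by a unitary character under a finite-index subgroup of $\Gamma_E$ and under a power of $\epsilon$, which we again call $\epsilon$. By property (T), the character is trivial on a finite-index subgroup $\Gamma\subset\Gamma_E$. Thus
\[\theta(\varphi)(g\Gamma)=\Theta\big((\varphi\circ g)\otimes\varphi_0\big)\]
defines a continuous $G$-map $\theta:\mathcal S(\R^n)\to C^\infty(X)$. With $D\varphi=\epsilon^{-n/2}\varphi(\cdot/\epsilon)$, it satisfies $\theta\circ D=\chi\theta$ for a constant $\chi$ of modulus one.

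Suppose that $\theta=0$. Then $\Theta(\varphi\otimes\varphi_1)=0$ for all $\varphi$, whenever $\varphi_1$ is the Heisenberg translate of $\varphi_0$ by the projection to $\mathbf C^m$ of an element of $\Lambda$. This projection is dense, because some archimedean place is omitted. So these translates span a dense subspace of $\mathcal S(\R^m)$, and $\Theta=0$, a contradiction. Furthermore, $\theta$ does not vanish on $C_c^\infty(\R^n\setminus\{0\})$. Indeed, $D$ has no eigenvalue of modulus one on distributions supported at $0$.

Let $\mathcal V$ be the space of smooth functions $\psi$ on $\R^n\setminus\{0\}$ with $D\psi=\chi\psi$. The map $\varphi\mapsto\varphi^\natural=\sum_{k\in\mathbf Z}\chi^{-k}D^k\varphi$ is a $G$-map from $C_c^\infty(\R^n\setminus\{0\})$ to $\mathcal V$. Choose $\beta\in C_c^\infty(\R^n\setminus\{0\})$ with $\sum_k\beta(\epsilon^kx)=1$. Then
\[(\beta\psi)^\natural=\psi,\qquad\theta(\beta\varphi^\natural)=\theta(\varphi).\]
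So $\psi\mapsto\theta(\beta\psi)$ is a nonzero continuous $G$-map from $\mathcal V$ to $C^\infty(X)$.

Fourier expansion in $\log|x|$ writes each $\psi\in\mathcal V$ as a smoothly convergent sum of homogeneous functions of degrees $-n/2+is$ with $s\in\R$. Hence the map is nonzero on the smooth vectors of some $\pi_{s,\pm}$. Projecting to a suitable $\cH_i$ gives an isomorphism of irreducible Harish-Chandra modules, and so a unitary equivalence. Now apply part (2).
\end{proof}

\section{Uniquely ergodic examples}\label{prod}
Let $G_0=PSL(2,\R)$, with $h^t=\left[\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right]$ and $a^r=\diag(e^{r/2},e^{-r/2})$. In $G=G_0^d$, put $u^t=(h^t,\dots,h^t)$ and $z^r=(h^r,I,\dots,I)$. We also write $a^r$ for $(a^r,\dots,a^r)$. Assume that $d>200$, and let
\[\kappa=1/d,\qquad\lambda_d=\tfrac\kappa2\big(1-\tfrac\kappa2\big).\]

\subsection{Construction of the lattice}
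Take a hyperbolic one-holed torus with geodesic boundary of length $\ell$, an interior simple closed geodesic of length $m$, and twist zero. Glue two copies along the boundary so that exchanging them is an orientation-preserving isometric involution $\iota$. This gives a continuous family $\Sigma(\ell,m)$ of surfaces of genus two.

The lowest Laplace eigenvalue $\lambda^-(\ell,m)$ on $\iota$-odd functions is positive and continuous. It tends to $0$ with $\ell$, as one sees from an odd test function equal to $\pm1$ outside the collar of the gluing curve. Take $d$ so large that $\lambda_d<\lambda^-(1,m)$ for all $m\in[1,2]$. Then for each such $m$ there is $\ell$ with $\lambda^-(\ell,m)=\lambda_d$.

A length spectrum is countable, so we obtain uncountably many isometry classes of surfaces. A commensurability class contains only countably many. We can therefore choose pairwise incommensurable surfaces $\Sigma_1,\dots,\Sigma_d$ with $\lambda^-=\lambda_d$. By Otal--Rosas \cite{OR}, a surface of genus two has at most one eigenvalue in $(0,\frac14]$, counted with multiplicity. Writing $X_i=T^1\Sigma_i=G_0/\Gamma_i$, we conclude that
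\begin{equation}\label{dec}
L^2(X_i)=\mathbf C\oplus\cH_i\oplus\mathcal T_i^{\rm even}\oplus\mathcal T_i^{\rm odd}.
\end{equation}
Here $\cH_i$ is the complementary series of eigenvalue $\lambda_d$, and it consists of odd functions. The last two summands are tempered, and $\frac14$ is not an eigenvalue.

The involution of $\Sigma_i$ corresponds to a lattice $\Gamma_i'\supset\Gamma_i$ with index two. Define
\[\Gamma=\Big\{(\gamma_i)\in\prod\Gamma_i':\ \gamma_i\notin\Gamma_i\text{ for an even number of }i\Big\}.\]
Then $L^2(X)\subset L^2(\prod X_i)$ is the sum of two spaces: the functions that are even in every variable, and those that are odd in every variable. So the small eigenvalues can enter only all together.

\begin{lem}
The flow $u^t$ is uniquely ergodic on $\prod X_i$, and hence on $X$.
\end{lem}
\begin{proof}
By Ratner's measure classification \cite{R91}, an ergodic invariant measure is the homogeneous measure on a closed orbit of a connected subgroup $M$. It projects to the Haar measure on each $X_i$, since horocycle flows on compact surfaces are uniquely ergodic \cite{Fur}. Horocycle flows on incommensurable surfaces are disjoint \cite{R83}, so it projects to the Haar measure on each $X_i\times X_j$. Thus the Lie algebra of $M$ surjects onto every pair of simple factors of $\mathfrak g$. By Goursat's lemma, it equals $\mathfrak g$.
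\end{proof}

\subsection{Reduction to one function}\label{reduce}
We need three estimates on $X_i$. First, if $f,f'$ lie in the tempered part of \eqref{dec}, then by \cite{CHH}
\begin{equation}\label{temp}
\langle f\circ h^t,f'\rangle\ll(1+|t|)^{-3/4}\|f\|_{C^1}\|f'\|_{C^1}.
\end{equation}
Second, since $\frac14$ is not an eigenvalue, \cite[Theorem 1.5]{FF} gives for such $f$
\begin{equation}\label{ff}
\Big\|\int_0^Tf\circ h^t\,dt\Big\|_\infty\ll\sqrt T\,\|f\|_{W^N}.
\end{equation}

For the third, realize $\cH_i$ in its line model. A vector $f$ corresponds to a function $\varphi$ on $\R$, and
\[\|f\|^2=\iint\varphi(x)\overline{\varphi(y)}\,|x-y|^{-\kappa}dx\,dy=\text{const}\cdot\int|\hat\varphi(\xi)|^2|\xi|^{\kappa-1}d\xi.\]
Real functions correspond to real functions. The vector $f\circ h^t$ corresponds to $\varphi(x+t)$, and $f\circ a^{-r}$ has Fourier transform $e^{r\kappa/2}\hat\varphi(e^r\xi)$. Schwartz functions are smooth vectors, and every smooth vector satisfies $\varphi(x)\ll(1+|x|)^{\kappa-2}\|f\|_{W^N}$.

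Put $\cD_if=\int\varphi$. Then $\langle f\circ h^t,f\rangle=\int\psi(x)|x-t|^{-\kappa}dx$, where the autocorrelation $\psi$ of $\varphi$ has the same decay as $\varphi$ and has integral $|\cD_if|^2$. Splitting the integral at $|x|=|t|/2$ gives
\begin{equation}\label{comp}
\langle f\circ h^t,f\rangle=|\cD_if|^2|t|^{-\kappa}+O\big(|t|^{-1}\|f\|_{W^N}^2\big)\qquad(|t|\geq1).
\end{equation}

Fix a real even $\beta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Let $p_i\in\cH_i$ have Fourier transform $\beta$, so that $\cD_ip_i=1$. Put $P=p_1\otimes\dots\otimes p_d\in C_0^\infty(X)$. Since $d\kappa=1$, \eqref{comp} gives $c_P(t)=|t|^{-1}+O(|t|^{\kappa-2})$. By \eqref{var},
\begin{equation}\label{varP}
\|S_T^wP\|^2=2\|w\|_2^2\,T\log T+O(T).
\end{equation}

\begin{lem}\label{one}
There is a distribution $\cD$ with $\cD(P)=1$ such that $\sn{f-\cD(f)P}_w=0$ for all $f\in C_0^\infty(X)$.
\end{lem}
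\begin{proof}
On each $X_i$, choose a real orthonormal eigenbasis of the elliptic operator defining the Sobolev norms, adapted to \eqref{dec}. Expand $f=\sum_eb_e\,e$ in products $e=e_1\otimes\dots\otimes e_d$. The coefficients decay faster than any power of the eigenvalues. In each $e$ that occurs, the factors are all even or all odd, and they are not all constant. There are four cases.
\begin{itemize}
\item The factors are even and exactly one is nonconstant. Then $\|S_T^we\|\ll\sqrt T$ by \eqref{ff}.
\item The factors are even and at least two are nonconstant. Then $c_e(t)\ll|t|^{-3/2}$ by \eqref{temp}.
\item The factors are odd and one is tempered. Then $c_e(t)\ll|t|^{-3/4-(d-1)\kappa}$.
\item Every $e_i$ lies in $\cH_i$. Put $\cD(e)=\prod\cD_ie_i$. Then $e-\cD(e)P$ is a telescoping sum of $d$ products, each having a factor in the kernel of the corresponding $\cD_i$. By \eqref{comp}, their correlations are $\ll|t|^{-1-(d-1)\kappa}$.
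\end{itemize}
Put $\cD(e)=0$ in the first three cases. In all cases $\|S_T^w(e-\cD(e)P)\|\ll\sqrt T$, with a constant that is polynomial in the eigenvalues. Summing against the coefficients $b_e$ proves the lemma.
\end{proof}

\subsection{Fourth moments}
Let $\cA_i\subset\cH_i$ be the space of real vectors with Fourier transform in $C_c^\infty(\R\setminus\{0\})$. Its elements are smooth and odd, and their mutual correlations along $h^t$ are Schwartz functions of $t$. The space is invariant under $h^t$ and $a^r$.

The spectral gap of $\Sigma_i$ tends to zero as $d$ grows. However, a product of two odd functions is even, so \eqref{temp} applies to it after subtracting the mean. This makes the exponent in the next lemma independent of $d$.

\begin{lem}\label{four}
Let $g_1,\dots,g_4\in\cA_i$, put $\gamma_k=g_k\circ h^{t_k}$, and let $D=\max|t_k-t_l|$. Then
\[\mu(\gamma_1\gamma_2\gamma_3\gamma_4)-\langle\gamma_1,\gamma_2\rangle\langle\gamma_3,\gamma_4\rangle-\langle\gamma_1,\gamma_3\rangle\langle\gamma_2,\gamma_4\rangle-\langle\gamma_1,\gamma_4\rangle\langle\gamma_2,\gamma_3\rangle\ll(1+D)^{-1/100}.\]
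\end{lem}
\begin{proof}
Assume that $t_1\leq\dots\leq t_4$ and that $D$ is large. Put $\Delta=\max(t_2-t_1,t_4-t_3)$. We use the bound $\|g\circ h^t\|_{C^1}\ll(1+|t|)^2\|g\|_{C^1}$.

Suppose first that $\Delta\leq D^{1/10}$. The last two pairings decay rapidly in $D$. The even functions $g_1\cdot(g_2\circ h^{t_2-t_1})$ and $g_3\cdot(g_4\circ h^{t_4-t_3})$ have $C^1$ norms $\ll D^{1/5}$. By \eqref{temp}, the covariance of $\gamma_1\gamma_2$ and $\gamma_3\gamma_4$ is $\ll D^{2/5-3/4}$, as required.

Suppose now that $\Delta>D^{1/10}$. One of $t_1,t_4$ is at distance at least $\Delta$ from the other three times. So all three pairings decay rapidly, and we must bound the moment itself. Let $H=D^{1/50}$. Let $q(t)=c(t-t_2)(t-t_3)$, with $c>0$ chosen so that $\max(q(t_1),q(t_4))=H$. If $\Delta=t_2-t_1$, then $t_3-t_1\geq\max(\Delta,D-\Delta)\geq D/2$. The other case is symmetric. Hence $c\leq2H/(\Delta D)$, and $|q'|+|q''|\ll H/\Delta$ on $[t_1,t_4]$.

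There is $Z\in\mathfrak{sl}_2(\R)$ with
\[\Ad(h^t)Z=\begin{bmatrix}-q'(t)/2&q(t)\\-q''/2&q'(t)/2\end{bmatrix}\qquad\text{for all }t.\]
Write $\Ad(h^{t_k})Z=q(t_k)E_{12}+B_k$, so that $\|B_k\|\ll H/\Delta$. The curve $y(r)=\exp(r\Ad(h^{t_k})Z)\,h^{-rq(t_k)}$ satisfies $y^{-1}y'=\Ad(h^{rq(t_k)})B_k$. Hence $y(r)=I+O(H^3/\Delta)$ for $0\leq r\leq1$, and
\[\gamma_k\circ\exp(rZ)=\gamma_k\circ h^{rq(t_k)}+O(D^{-1/25}).\]
The measure $\mu$ is invariant under $\exp(rZ)$, and $q(t_2)=q(t_3)=0$. Averaging over $r$ gives
\[\mu(\gamma_1\gamma_2\gamma_3\gamma_4)\ll\Big\|\int_0^1(\gamma_1\circ h^{rq(t_1)})(\gamma_4\circ h^{rq(t_4)})\,dr\Big\|+D^{-1/25}.\]
The square of this norm is
\[\int_0^1\!\!\int_0^1\langle f_1\circ h^{t_1},f_4\circ h^{t_4}\rangle\,dr\,dr',\qquad f_k=(g_k\circ h^{rq(t_k)})(g_k\circ h^{r'q(t_k)}).\]
The functions $f_1,f_4$ are even, with $C^1$ norms $\ll H^2$. By \eqref{temp}, the integrand is $\mu(f_1)\mu(f_4)+O(H^4D^{-3/4})$. For the index $k$ with $q(t_k)=H$, we have $\mu(f_k)\ll(1+H|r-r'|)^{-2}$. So the double integral is $\ll1/H$, and the moment is $\ll H^{-1/2}=D^{-1/100}$.
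\end{proof}

Let $\cA=\cA_1\otimes\dots\otimes\cA_d$ be the algebraic tensor product. For $F,F'\in\cA$ and fixed $w$, put
\[N_L(F)=L^{-1/2}S_L^wF,\qquad[F,F']=\int_\R\langle F\circ u^t,F'\rangle\,dt.\]

\begin{lem}\label{wick}
For $F_1,\dots,F_4\in\cA$, as $L\to\infty$ we have $\langle N_L(F_1),N_L(F_2)\rangle\to\|w\|_2^2[F_1,F_2]$ and
\[\mu\Big(\prod_{k=1}^4N_L(F_k)\Big)\to\|w\|_2^4\big([F_1,F_2][F_3,F_4]+[F_1,F_3][F_2,F_4]+[F_1,F_4][F_2,F_3]\big).\]
\end{lem}
\begin{proof}
The first limit follows from the polarized form of \eqref{var}. For the second, we may assume that each $F_k$ is a product. Then $\mu(\prod_kF_k\circ u^{t_k})$ is a product of $d$ moments. By Lemma \ref{four}, each of them is a sum of three pairings and a remainder. Expand the product and integrate against $L^{-2}\prod w(t_k/L)$.

The three terms that use the same pairing in all $d$ factors give the stated limit. A term containing two different pairings decays rapidly in $D$, so it contributes $O(L^{-1})$. A term containing a remainder and the pairing $(12)(34)$ is
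\[\ll(1+|t_1-t_2|)^{-2}(1+|t_3-t_4|)^{-2}(1+|t_1-t_3|)^{-1/100},\]
so it contributes $O(L^{-1/100})$. The other pairings are treated in the same way. Finally, the product of the $d$ remainders contributes
\[\ll L^{-1}\int_0^{O(L)}(1+D)^{2-d/100}dD,\]
which tends to zero because $d>200$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
By Lemmas \ref{closed} and \ref{one} and \eqref{varP}, it remains to show that $P$ is Brownian.

Let $g_i=p_i-e^{-\kappa/2}p_i\circ a^{-1}$. Its Fourier transform $\beta(\xi)-\beta(e\xi)$ is supported in $e^{-1}\leq|\xi|\leq2$, so $g_i\in\cA_i$. By telescoping, $p_i=\sum_{l\geq0}e^{-l\kappa/2}g_i\circ a^{-l}$ in $L^2$. Let $m$ range over the $d$-tuples of nonnegative integers with $\min m_i=0$. Put $|m|=\sum m_i$ and $g_m=\bigotimes_ig_i\circ a^{-m_i}$. Since $d\kappa=1$,
\[P=\sum_me^{-\kappa|m|/2}\sum_{j\geq0}e^{-j/2}g_m\circ a^{-j}.\]

Some $m_i$ vanishes, so $c_{g_m}(t)\ll(1+|t|)^{-2}$ uniformly in $m$. By \eqref{var},
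\[\|S_T^w(g_m\circ a^{-j})\|^2\ll T\min(T,e^j).\]
For fixed $m$, these integrals have disjoint $z$-spectra when the values of $j$ differ by at least $2$. Therefore, for $0\leq j_0\leq\log T$ and uniformly in $m$,
\begin{equation}\label{tail}
\Big\|S_T^w\sum_{j\geq j_0}e^{-j/2}g_m\circ a^{-j}\Big\|^2\ll T(1+\log T-j_0).
\end{equation}
Let $P_M$ be the part of $P$ with $|m|\leq M$. Taking $j_0=0$ in \eqref{tail} gives $\sn{P-P_M}_w\to0$ as $M\to\infty$. By Lemma \ref{closed}, it suffices to treat
\[P_M=\sum_{j\geq0}e^{-j/2}F\circ a^{-j},\qquad F=\sum_{|m|\leq M}e^{-\kappa|m|/2}g_m\in\cA.\]

Let $J=\lfloor\log T-\sqrt{\log T}\rfloor$ and $Y_j=T^{-1/2}e^{-j/2}S_T^w(F\circ a^{-j})$ for $0\leq j<J$. By \eqref{tail},
\[S_T^wP_M=\sqrt T\sum_{j<J}Y_j+o(\sqrt{T\log T})\]
in $L^2$. Condition (a) of Proposition \ref{gauss} holds with $K=M+1$. Put $L=Te^{-j}$ and $F^{(k)}=e^{-k/2}F\circ a^{-k}\in\cA$. A change of variable gives
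\[Y_{j+k}\circ a^j=N_L(F^{(k)})\qquad(j+k<J).\]
Here $L\to\infty$ uniformly in $j<J$. By Lemma \ref{wick}, the $Y_j$ are bounded in $L^4$, which gives (b). The same lemma gives (d), with
\[v=\|w\|_2^2\Big([F,F]+2\sum_{k\geq1}[F,F^{(k)}]\Big).\]
The sum is finite by (a), and the factor in parentheses does not depend on $w$.

To check (c), fix $k$. Write $F'=F^{(k)}$, $F_r=F\circ z^r$ and $F'_r=F'\circ z^r$. Since $a^jz^ra^{-j}=z^{re^j}$, Lemma \ref{wick} shows that, for fixed $r$ and uniformly in $j<J-k$,
\[\langle Q_j,Q_j\circ z^{re^j}\rangle\longrightarrow C(r)=\|w\|_2^4\big([F,F_r][F',F'_r]+[F,F'_r][F',F_r]\big).\]
Each bracket is a finite sum of integrals $\int c_1(t-r)\,c_2(t)\cdots c_d(t)\,dt$ with Schwartz functions $c_i$. Hence $C(r)\to0$ as $|r|\to\infty$. The $Q_j$ are bounded in $L^2$, so dominated convergence gives
\[\limsup_{T\to\infty}\max_j\Big\|\frac1R\int_0^RQ_j\circ z^{re^j}dr\Big\|^2\leq\frac1{R^2}\int_0^R\!\!\int_0^R|C(r-r')|\,dr\,dr'.\]
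The right side tends to zero as $R\to\infty$, which proves (c). By Proposition \ref{gauss}, $P_M$ is Brownian. This completes the proof.\qed

\end{document}
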